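\documentclass[10pt, reqno]{amsart}
\usepackage{a4wide}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\res}{\operatorname{res}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\len}{\operatorname{length}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Zl}{\overline{\mathbb{Z}}_l}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
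\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\title[Tate cohomology of global base change lifts]{Tate cohomology of
global base change lifts and central values of Rankin--Selberg
$L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $l$ be an odd prime and let $E/F$ be a Galois extension of totally
real fields whose group is an $l$-group. Let $\pi$ be an automorphic
representation of a definite unitary group over $F$ whose Galois
representation is residually irreducible and Fontaine--Laffaille. The
projector onto $\pi$ becomes integral after multiplication by a
generator of the Fitting ideal of the adjoint Selmer group. When this
operator is non-zero modulo $l$, we show that it is induced on Tate
cohomology by the corresponding operator for the base change of $\pi$ to
$E$. We apply this to Gan--Gross--Prasad periods on
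${\rm U}(n)\times{\rm U}(n+1)$, for every $n\geq2$. If the normalized
period over $F$ is an $l$-adic unit, then
$L(\frac12,\Pi\times\Pi'\otimes\tau)\neq0$ for every representation
$\tau$ of ${\rm Gal}(E/F)$. When the bad places split in $E$, we also
obtain an exact formula of Bloch--Kato type for
$L(\frac12,\Pi_E\times\Pi'_E)/L(1,{\rm Ad})$. The new ramified places
are only required to be prime to $l$, to split in the CM field and to
have unit Euler factor. The proof uses a determinant in the deformation
ring and integral Kirillov models.
\end{abstract}

\maketitle

\section{Introduction}

Smith theory compares the mod-$l$ cohomology of a space with that of the
fixed points of an $l$-group acting on it. Treumann and Venkatesh
\cite{TV} applied it to locally symmetric spaces. Among other transfers,
they obtained the base change of mod-$l$ systems of Hecke eigenvalues
along a cyclic extension $E/F$ of degree $l$. They conjectured that Tate
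cohomology realizes these transfers locally, and Feng \cite{Feng} has
proved this at the level of semisimple parameters. For $\GL_n$, following
work of Ronchetti \cite{Ron}, Dhar and Nadimpalli \cite{DN} studied the
base change lift in characteristic zero of a generic representation.
They showed that the Tate cohomology of its Whittaker lattice recovers,
up to a Frobenius twist, the generic constituent of the reduction of the
original representation.

This article treats the global form of their question. The theorem of
Treumann and Venkatesh says that the eigenvalues of an automorphic form
$\phi$ over $F$ occur modulo $l$ over $E$. It does not say that an
integral form in the classical base change lift restricts to the
Frobenius twist of $\phi$. The restriction of such a form could be zero,
with the Tate cohomology being carried by other forms congruent to it.
The finer statement is the one needed to carry periods, and therefore
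$L$-values, from $F$ to $E$. We prove it for definite unitary groups, and
for arbitrary $l$-groups in place of $\mathbb Z/l\mathbb Z$.

We need some notation to state the consequences. Let $F$ be a totally
real field and let $K$ be a totally imaginary quadratic extension of $F$.
Let $V$ be a totally positive definite hermitian space over $K$ of
dimension $n\geq2$, and let $V'=V\oplus K$. Let $\pi$ and $\pi'$ be
automorphic representations of $G={\rm U}(V)$ and $G'={\rm U}(V')$ whose
standard transfers $\Pi$ and $\Pi'$ to $\GL_n(\mathbb A_K)$ and
$\GL_{n+1}(\mathbb A_K)$ are cuspidal. Assume that the period over the
diagonal copy of $G$ is non-zero on $\pi\otimes\pi'$. By \cite{BPLZZ},
this implies $L(\frac12,\Pi\times\Pi')\neq0$. We fix a sufficiently large
finite set $\Sigma$ of finite places of $F$, and a level supported on
$\Sigma$. Let $J_F$ be the sum of the squared periods over an orthonormal
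basis of the forms of this level with transfer $\Pi\otimes\Pi'$. With the
normalization of \S\ref{setup}, it is a non-zero algebraic number.

Fix a prime $l$ and an isomorphism $\mathbb C\simeq\overline{\mathbb Q}_l$.
Let $\cO$ be the ring of integers of a large finite extension of
$\mathbb Q_l$, with normalized valuation $\ord$. For a totally real
extension $E/F$ and a finite set $S\supset\Sigma$ of places prime to $l$,
let $\Sel_S(E)$ be the direct sum of the adjoint Selmer groups of $\pi$
and $\pi'$ over $E$, with no condition at $S$ (see \S\ref{defrings}). We
say that $l$ is {\it good} if the following conditions hold.
\begin{enumerate}
\item[(G1)] We have $l>n+1$, and $l$ is prime to $\Sigma$. The Galois
representations of $\Pi$ and $\Pi'$ have absolutely irreducible
reductions, and each has its Hodge--Tate weights in an interval of length
$l-2$.
\item[(G2)] We have $\ord(J_F)=-\len_\cO\Sel_\Sigma(F)$.
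\end{enumerate}
Under (G1) the inequality $\geq$ always holds, so (G2) says that a
normalized period is a unit. A finite place $v\notin\Sigma$ of $F$ is
called {\it admissible} if it is prime to $l$, it splits in $K$, and the
Euler factor $L_v(\frac12,\Pi\times\Pi')$ is an $l$-adic unit. We write
$\Pi_E$ and $\Pi'_E$ for the base change lifts to $KE$, and
$L(s,\Ad_E)$ for the product of the two adjoint $L$-functions over $E$.

\begin{theorem}\label{main}
Let $l$ be good, let $Q$ be a finite set of admissible places, and put
$S=\Sigma\cup Q$. Let $E/F$ be any Galois extension of $l$-power degree
which is unramified outside $S$.
\begin{enumerate}
\item For every complex representation $\tau$ of $\Gal(E/F)$, we have
$L(\frac12,\Pi\times\Pi'\otimes\tau)\neq0$.
\item There is a constant $\Omega\in\mathbb C^\times$, independent of $E$
and $Q$, such that
$$
\ord\left(\Omega^{[E:F]}\,
\frac{L^S(\frac12,\Pi_E\times\Pi'_E)}{L^S(1,\Ad_E)}\right)
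=-\len_\cO\Sel_S(E)
$$
whenever the places of $\Sigma$ split completely in $E$.
\end{enumerate}
Suppose that each of $\Pi$ and $\Pi'$ either has a supercuspidal
component or comes from a symmetric power of an elliptic curve over $F$
without complex multiplication. Then all but finitely many primes $l$ are
good.
\end{theorem}

The Bloch--Kato conjecture predicts a formula for each of the two
$L$-values in (2). When the Rankin--Selberg Selmer group vanishes, (2)
has the form of the quotient of these two formulas. We do not prove the
two formulas separately. We also do not treat ramification above $l$, or
at places outside $\Sigma$ which are inert in $K$. There is no
ordinarity hypothesis, and the Frobenius classes at $Q$ are restricted
only by the condition on the Euler factor.

\begin{corollary}\label{elliptic}
Let $A$ and $A'$ be elliptic curves over $\mathbb Q$ without complex
multiplication, let $K$ be an imaginary quadratic field, and let
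$n\geq2$. Assume that
$L(n,{\rm Sym}^{n-1}A_K\times{\rm Sym}^nA'_K)\neq0$. For all but finitely
many $l$, there is a set $\mathcal Q$ of primes $q\equiv1\bmod l$, of
positive density, such that
$$
L(n,{\rm Sym}^{n-1}A_K\times{\rm Sym}^nA'_K\otimes\tau)\neq0
$$
for every Artin representation $\tau$ over $\mathbb Q$ which is
unramified outside $\mathcal Q$ and whose image is an $l$-group.
\end{corollary}

There are many non-abelian $\tau$ of this kind. By the Golod--Shafarevich
theorem, the maximal pro-$l$ extension of $\mathbb Q$ unramified outside
four primes of $\mathcal Q$ is infinite, while its maximal abelian
subextension is finite.

For twists by characters, non-vanishing can be propagated by congruences
between modular symbols. See \cite{FKK} and \cite{KN} for $\GL_2$, and
\cite{Jan} for cyclotomic twists on $\GL_n\times\GL_{n+1}$. To repeat such
an argument in a tower of fields, one has to know how integral periods
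behave under base change. This question goes back to Hida; for quadratic
extensions it is studied in \cite{TU} and \cite{Ric}. For elliptic
curves, congruences between non-abelian twists are predicted by
non-commutative Iwasawa theory (\cite{CFKSV}, \cite{DD}).

We now describe the result on Tate cohomology from which Theorem
\ref{main} is deduced. Let $\Gamma=\Gal(E/F)$, and let $\cS_F$ and
$\cS_E$ be the $\cO$-modules of integral automorphic forms on $G$ over
$F$ and $E$. Restriction of functions, with the Frobenius twist removed,
gives a surjection $\res$ from $\cS_E^\Gamma$ onto the reduction of
$\cS_F$. Let $e_F$ and $e_E$ be the projectors attached to $\pi$ and to
its base change lift. Let $\eta_F$ and $\eta_E$ generate the Fitting
ideals of their adjoint Selmer groups. The operators $\eta_Fe_F$ and
$\eta_Ee_E$ are integral. If the first is non-zero modulo the maximal
ideal of $\cO$, we prove in Theorem \ref{projector} that
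\begin{equation}\label{intro_identity}
\res\circ(\eta_Ee_E)=(\eta_Fe_F)\circ\res
\end{equation}
for a suitable choice of the generator $\eta_E$.

The proof starts from the fact, used by Hida \cite[Chapter 5]{Hida}, that
the deformation ring $R_F$ is the ring of coinvariants of $R_E$. We lift
$g$ relations among $g$ generators of $R_F$ to $R_E$, and take all their
$\Gamma$-conjugates. The determinant of this square system of relations
annihilates the ideal of the lift, as in the work of Wiebe, Tate, Wiles
and Lenstra on complete intersections (see \cite{dSRS}). The main point is
that its class in Tate cohomology is a norm, and that we know how norms
act on restricted forms. No patching argument and no multiplicity one
theorem modulo $l$ is used over $E$.

It remains to check the hypothesis of (\ref{intro_identity}) when
arbitrary ramification is allowed at $Q$. Such a statement is usually
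deduced from Ihara's lemma. We use the period instead. At a place of $Q$
it is a Rankin--Selberg integral, and it can be computed in the integral
Kirillov model, as in \cite{DN}.

Like \cite{LTXZZ}, we use the endoscopic classification of generic
automorphic representations of unitary groups \cite{KMSW}.

\section{Deformation rings and base change}
In this section, we compare the deformation rings over $F$ and $E$, and
we construct the determinant mentioned above.

\subsection{}
Let $l$ be an odd prime. Let $\cK\subset\overline{\mathbb Q}_l$ be a
finite extension of $\mathbb Q_l$, with ring of integers $\cO$,
uniformizer $\varpi$ and residue field $k$. We enlarge $\cK$ when
necessary; this multiplies valuations and lengths by the same factor. Let
$E/F$ be a Galois extension whose group $\Gamma$ has order $d$, a power of
$l$. Since $d$ is odd, $E$ is totally real and $\Gal(KE/K)=\Gamma$. The
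letter $M$ denotes either of the fields $F$ and $E$, and $\Gal_M$ is its
absolute Galois group. A set of places of $F$ and the set of places of $E$
above it are denoted by the same letter.

\subsection{}
For an $\cO[\Gamma]$-module $X$, put
$$
\widehat T(X)=X^\Gamma\Big/\Big(\varpi X^\Gamma+
\sum_{\Gamma'\subsetneq\Gamma}{\rm tr}_{\Gamma'}^{\Gamma}X^{\Gamma'}\Big).
$$
This is the Brauer quotient of $X$. When $d=l$, it is
$\widehat H^0(\Gamma,X)\otimes_\cO k$. If $A$ is a commutative
$\cO$-algebra with an action of $\Gamma$, then $\widehat T(A)$ is a ring.
It acts on $\widehat T(X)$ for every $\Gamma$-equivariant $A$-module $X$.
The norm $\Nm(a)=\prod_{\gamma\in\Gamma}\gamma(a)$ induces a ring
homomorphism $A\rightarrow\widehat T(A)$. Indeed, the terms in the
expansion of $\Nm(a+b)$ are indexed by the subsets of $\Gamma$. Only two
subsets are fixed by $\Gamma$, and the sum over any other orbit is a
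trace.

\begin{lemma}\label{determinant}
Let $a_{ij}(\gamma)\in A$, for $1\leq i,j\leq g$ and $\gamma\in\Gamma$.
Let $\mathbf a$ be the square matrix indexed by
$\{1,\dots,g\}\times\Gamma$ whose entry in row $(i,\delta)$ and column
$(j,\delta\gamma)$ is $\delta(a_{ij}(\gamma))$. Let $\mathbf b$ be the
$g\times g$ matrix with entries $\sum_\gamma a_{ij}(\gamma)$. Then
$\det\mathbf a$ belongs to $A^\Gamma$, and
$\det\mathbf a=\Nm(\det\mathbf b)$ in $\widehat T(A)$.
\end{lemma}
\begin{proof}
The group $\Gamma$ acts on the index set by left translation, and
$\mathbf a_{\delta x,\delta y}=\delta(\mathbf a_{x,y})$. For a permutation
$s$ of the index set, put $t(s)={\rm sgn}(s)\prod_x\mathbf a_{x,sx}$. Then
$\delta(t(s))=t(\delta s\delta^{-1})$. Hence $\det\mathbf a$ is invariant,
and its class in $\widehat T(A)$ is the sum of the $t(s)$ over those $s$
which commute with $\Gamma$. These are the maps
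$s(i,\delta)=(s_0(i),\delta\gamma_i)$, where $s_0$ is a permutation of
$\{1,\dots,g\}$ and $\gamma_i\in\Gamma$. Right translations have odd
order, so ${\rm sgn}(s)={\rm sgn}(s_0)^d$. Therefore
$$
t(s)=\Nm\Big({\rm sgn}(s_0)\prod_ia_{i,s_0(i)}(\gamma_i)\Big).
$$
The lemma follows by summing, since $\Nm$ is additive in $\widehat T(A)$.
\end{proof}

\subsection{}\label{defrings}
Let $\rho:\Gal_K\rightarrow\GL_m(\cO)$ be the Galois representation
attached to a regular algebraic conjugate self-dual cuspidal
representation of $\GL_m(\mathbb A_K)$ (\cite{CH}, \cite{Car}). We assume
that $l>m$, that $l$ is unramified in $K$, that $\rho$ is crystalline with
Hodge--Tate weights in an interval of length $l-2$, and that
$\overline\rho$ is absolutely irreducible. Let $S$ be a finite set of
finite places of $F$ prime to $l$. We assume that $K/F$ and $E/F$ are
unramified at the finite places outside $S$, and that $\rho$ is unramified
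outside $S$ and $l$.

The restriction of $\overline\rho$ to $\Gal_{KE}$ is absolutely
irreducible. Indeed, the number of its isotypic components is a power of
$l$ which is at most $m$, so it is one. The multiplicity space is then an
irreducible projective representation of an $l$-group in characteristic
$l$, so it has dimension one. Since $\Gamma$ has no non-trivial characters
in characteristic $l$, this restriction has no extension to $\Gal_K$ other
than $\overline\rho$.

Let $\mathcal G_m=(\GL_m\times\GL_1)\rtimes\{1,\jmath\}$ be the group of
\cite[Section 2.1]{CHT}, and let $r:\Gal_F\rightarrow\mathcal G_m(\cO)$
extend $\rho$. Let $R_M=R_{M,S}$ be the universal ring for the
deformations of $\overline r|_{\Gal_M}$ which have the same multiplier as
$r$, are Fontaine--Laffaille above $l$, and are unramified outside $S$ and
$l$ (see \cite[Section 2]{CHT} and \cite[Section 3]{LTXZZ}). It is
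topologically generated by the traces of the elements of $\Gal_{KM}$
(\cite[Lemma 2.1.12]{CHT}). Let $\fp_M$ be the kernel of the map
$R_M\rightarrow\cO$ defined by $r$. The Pontryagin dual of $\fp_M/\fp_M^2$
is the Selmer group
$$
\Sel_S(M,{\rm ad}\,r)\subset H^1(M,{\rm ad}\,r\otimes\cK/\cO)
$$
of classes which are Fontaine--Laffaille above $l$ and unramified outside
$S$ and $l$. We denote by $\eta_M=\eta_{M,S}$ a generator of the Fitting
ideal of the $\cO$-module $\fp_M/\fp_M^2$. Thus $\ord(\eta_M)$ is the
length of this Selmer group.

For $x\in\Gal_F$ and a lifting $s$ of $\overline r|_{\Gal_E}$, the map
$h\mapsto r(x)^{-1}s(xhx^{-1})r(x)$ is again a lifting. This defines an
action of $\Gamma$ on $R_E$ which preserves $\fp_E$. Restriction of
deformations gives a homomorphism $\mu:R_E\rightarrow R_F$.

\begin{lemma}\label{coinvariants}
The map $\mu$ is surjective. Its kernel is generated by the elements
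$\gamma(t)-t$, for $\gamma\in\Gamma$ and $t\in R_E$.
\end{lemma}
\begin{proof}
Let $A$ be an Artinian coefficient ring, and let $C$ be the kernel of
$\GL_m(A)\rightarrow\GL_m(k)$. We must show that restriction is a
bijection from the deformations over $F$ to the $\Gamma$-invariant
deformations over $E$. Let $s$ be a lifting over $E$. An element of $C$
which centralizes $s$ is a scalar $z$, by Schur's lemma. Conjugation by
$s(h)$, for $h\notin\Gal_{KE}$, inverts $z$. Since $l$ is odd, we get
$z=1$.

Suppose that the class of $s$ is invariant. For each $x\in\Gal_F$, there
is then a unique $b(x)\in r(x)C$ such that
$s(xhx^{-1})=b(x)s(h)b(x)^{-1}$ for all $h\in\Gal_E$. By uniqueness, $b$
is a homomorphism which extends $s$, and it is the only lifting of
$\overline r$ with the multiplier of $r$ which does so. It is unramified
outside $S$ and $l$, since $E/F$ is unramified outside $S$. It is also
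Fontaine--Laffaille above $l$. Indeed, $E/F$ is unramified there, the
Fontaine--Laffaille functor is fully faithful and commutes with unramified
base change, and Fontaine--Laffaille modules satisfy Galois descent.
\end{proof}

\subsection{}
We can now construct the determinant.

\begin{proposition}\label{delta}
There are elements $\Delta_F\in R_F$, $\Delta_E\in R_E^\Gamma$ and
$t\in R_E$ with the following properties.
\begin{enumerate}
\item We have $\fp_F\Delta_F=0$, $\fp_E\Delta_E=0$ and
$\Delta_F\equiv\eta_F\bmod\fp_F$.
\item We have $\mu(t)=\Delta_F$, and $\Delta_E=\Nm(t)$ in
$\widehat T(R_E)$.
\item Let $\mathbb T$ be a quotient of $R_E$ which is finite and flat over
$\cO$, and assume that the image of $\Delta_E$ is not in
$\varpi\mathbb T$. Then $R_E=\mathbb T$, this ring is a complete
intersection, and $\Delta_E\bmod\fp_E$ generates $\eta_E\cO$.
\end{enumerate}
\end{proposition}
\begin{proof}
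Let $x_1,\dots,x_g$ generate $\fp_E$. Let $P_E$ be the power series ring
over $\cO$ in variables $X_{j,\gamma}$, for $1\leq j\leq g$ and
$\gamma\in\Gamma$, with the action $\delta(X_{j,\gamma})=X_{j,\delta\gamma}$.
The map $X_{j,\gamma}\mapsto\gamma(x_j)$ is an equivariant surjection
$P_E\rightarrow R_E$; let $I$ be its kernel. The elements of $I$ have no
constant term. Put $P_F=\cO[[X_1,\dots,X_g]]$, and let
$\mu:P_E\rightarrow P_F$ send $X_{j,\gamma}$ to $X_j$. Lemma
\ref{coinvariants} gives $R_F=P_F/\mu(I)$.

The module $\fp_F/\fp_F^2$ is the quotient of $\cO^g$ by the linear parts
of the elements of $\mu(I)$. Since $\cO$ is a discrete valuation ring, we
can choose $f_1,\dots,f_g\in I$ such that the linear parts of the
$\mu(f_i)$ have determinant $\eta_F$. Write
$$
f_i=\sum_{j,\gamma}a_{ij}(\gamma)X_{j,\gamma},\qquad a_{ij}(\gamma)\in P_E,
$$
and form the matrices $\mathbf a$ and $\mathbf b$ of Lemma
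\ref{determinant}. Then $\mathbf a$ expresses the $gd$ elements
$\delta(f_i)$ of $I$ in terms of the $X_{j,\gamma}$, and $\mu(\mathbf b)$
expresses the $\mu(f_i)$ in terms of the $X_j$. Let $\Delta_E$ and $t$ be
the images of $\det\mathbf a$ and $\det\mathbf b$ in $R_E$, and put
$\Delta_F=\mu(t)$. Cramer's rule gives (1), and Lemma \ref{determinant}
gives (2).

For (3), write $\mathbb T/\varpi=k[[X]]/\overline I$, where $X$ is the
column of the $gd$ variables. Let $f$ be the column of the reductions of
the $\delta(f_i)$. The Fitting ideal of the maximal ideal of
$\mathbb T/\varpi$ contains the image of $\det\mathbf a$, which is
non-zero. A theorem of Wiebe says that a Noetherian local ring whose
maximal ideal has non-zero Fitting ideal is a zero-dimensional complete
intersection (\cite[Theorem 2.3.16]{BH}). So $\overline I$ is generated by
a column $h$ of $gd$ elements. Write $h=\mathbf uX$ and $f=\mathbf ch$.

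The matrices $\mathbf a$ and $\mathbf{cu}$ define two maps from the Koszul
complex of $f$ to that of $X$. The latter is a resolution, so these maps
are homotopic. In the top degree, this gives
$$
\det\mathbf a\equiv\det\mathbf c\,\det\mathbf u\pmod{\overline I}.
$$
The maximal ideal kills $\det\mathbf u$ modulo $\overline I$, so
$\det\mathbf c$ is a unit. Thus $f$ generates $\overline I$. The composite
of the surjections
$$
P_E/(\delta(f_i))_{i,\delta}\longrightarrow R_E\longrightarrow\mathbb T
$$
is therefore bijective modulo $\varpi$. As $\mathbb T$ is flat, Nakayama's
lemma shows that it is bijective. In particular, $\fp_E/\fp_E^2$ is
presented by the square matrix $\mathbf a(0)$, and (3) follows.
\end{proof}

\section{Rankin--Selberg integrals on Whittaker lattices}
In this section, we prove the local result which controls the places of
$Q$. We identify $\mathbb C$ with $\overline{\mathbb Q}_l$, and we write
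$a\sim b$ if $a\in b\Zl^\times$.

\subsection{}\label{local_setup}
Let $F_0$ be a $p$-adic field, with $p\neq l$. Put
$\bG_0=\GL_n(F_0)\times\GL_{n+1}(F_0)$, and embed $H_0=\GL_n(F_0)$ in it by
$h\mapsto(h,{\rm diag}(h,1))$. Let $\mathbf K$ and $K_H$ be the standard
maximal compact subgroups. Let $\mathbf N\subset\mathbf P$ be the products
of the upper unipotent and of the mirabolic subgroups of the two factors.
Haar measures are chosen so that open pro-$p$ subgroups have volume in
$p^{\mathbb Z}$. Let $\psi$ be an additive character of conductor zero,
and let $\Psi$ be the generic character of $\mathbf N$ defined by
$\psi^{-1}$ on the first factor and by $\psi$ on the second.

Let $\sigma=\sigma_n\otimes\sigma_{n+1}$ be an unramified tempered
representation of $\bG_0$ whose Satake parameters are $l$-adic units. We
identify $\sigma$ and $\sigma^\vee$ with their Whittaker models for $\Psi$
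and $\Psi^{-1}$. Let $\mathbb W^0(\sigma)$ and $\mathbb W^0(\sigma^\vee)$
be the submodules of $\Zl$-valued functions. By the Shintani formula, they
contain the spherical functions $W_0$ and $W_0^\vee$ with value $1$ at the
identity. Put
$$
B(W,W^\vee)=\int_{\mathbf N\backslash\mathbf P}W(x)W^\vee(x)\,dx,\qquad
Z(W)=\int_{(\mathbf N\cap H_0)\backslash H_0}W(h)\,dh,
$$
and define $Z^\vee$ on $\sigma^\vee$ in the same way as $Z$. These
integrals converge absolutely. The pairing $B$ is non-degenerate and
$\bG_0$-invariant, and restriction to $\mathbf P$ is injective on $\sigma$
(\cite{Ber}). The form $Z$ spans ${\rm Hom}_{H_0}(\sigma,\mathbb C)$
(\cite{AGRS}). Write $L(s,\sigma)$ for $L(s,\sigma_n\times\sigma_{n+1})$.
The unramified computations of \cite{JS} give
\begin{equation}\label{unramified}
B(W_0,W_0^\vee)\sim\vol(\mathbf K)L(1,\sigma,\Ad),\qquad
Z(W_0)\sim\vol(K_H)L(\tfrac12,\sigma),
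\end{equation}
and similarly for $Z^\vee$.

We use the following fact about the mirabolic group.
\begin{enumerate}
\item[(K)] If a $\Zl[\mathbf P]$-submodule $X$ of
${\rm Ind}_{\mathbf N}^{\mathbf P}(\Psi,\Zl)$ contains a function with a
unit value, then $X$ contains the compact induction
${\rm ind}_{\mathbf N}^{\mathbf P}(\Psi,\Zl)$.
\end{enumerate}
Indeed, the theory of derivatives gives a functorial map
${\rm ind}_{\mathbf N}^{\mathbf P}(X_{\mathbf N,\Psi})\rightarrow X$. For
the full induced module, evaluation at the identity identifies the
coinvariants with $\Zl$, and this map is the inclusion of the compact
induction. (See \cite[Section 3.1]{EH}, applied to each of the two
factors.) The hypothesis in (K) says that $X_{\mathbf N,\Psi}$ maps onto
$\Zl$.

\subsection{}
Let $U$ be an open pro-$p$ subgroup of $\bG_0$. For $g\in\bG_0$, let $[g]$
be the operator on $\sigma^U$ defined by the double coset $UgU$. Let
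$z_U\in\sigma^U$ be the vector such that
$$
B(z_U,W^\vee)=Z^\vee(W^\vee)\qquad\text{for all }W^\vee\in(\sigma^\vee)^U.
$$
The numbers $Z([g]z_U)$ are values of the local relative character studied
in \cite{Zha}.

\begin{proposition}\label{local}
Assume that $L(\frac12,\sigma)$ and $L(\frac12,\sigma^\vee)$ are $l$-adic
units. Then $Z([g]z_U)\in\Zl$ for all $U$ and $g$. If $U$ is sufficiently
small, then $Z([g]z_U)$ is a unit for some $g$.
\end{proposition}
\begin{proof}
We first show that $Z$ is integral on $\mathbb W^0(\sigma)$. Decompose the
integral according to the valuation of $\det h$. This gives a Laurent
series $\sum_rc_rX^r$ with coefficients in $\Zl$, whose value at $X=1$ is
$Z(W)$. Its product with the inverse of the Euler factor is a Laurent
polynomial (\cite{JPSS}). This polynomial has coefficients in $\Zl$,
because the inverse of the Euler factor does. Putting $X=1$, we get
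$Z(W)\in L(\frac12,\sigma)\Zl=\Zl$. The same argument applies to $Z^\vee$.

Let $C=C_n\times C_{n+1}$ be an open pro-$p$ subgroup of $\mathbf P$ such
that $\Psi$ is trivial on $\mathbf N\cap C$. By (K), there is a function
$W_C\in\mathbb W^0(\sigma)$ whose restriction to $\mathbf P$ is supported
on $\mathbf NC$ and equals $1$ on $C$. Define
$W_C^\vee\in\mathbb W^0(\sigma^\vee)$ in the same way. If $W\in\sigma$ is
fixed by $C$, then $B(W,W_C^\vee)\sim W(1)$. Let $\epsilon_U$ be the
averaging operator over $U$, which preserves integrality. For $g\in\bG_0$
and $C$ sufficiently small, we get
$$
z_U(g)\sim B(gz_U,W_C^\vee)=B(z_U,\epsilon_Ug^{-1}W_C^\vee)
=Z^\vee(\epsilon_Ug^{-1}W_C^\vee)\in\Zl.
$$
So $z_U$ lies in $\mathbb W^0(\sigma)$, and the first assertion follows.

The function $W_C$ is a tensor product $W_{C_n}\otimes W_{C_{n+1}}$. Fix
$C_n$, and choose $C_{n+1}$ so small that its intersection with
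$\GL_n(F_0)$ fixes $W_{C_n}$ and $W_{C_n}^\vee$. We take both to be
principal congruence subgroups. Then $Z(W_C)$ and $Z^\vee(W_C^\vee)$ are
units. Suppose that $U$ fixes $W_C$ and $W_C^\vee$. The unit
$B(z_U,W_C^\vee)$ is a finite $\Zl$-linear combination of values of $z_U$
on $\mathbf P$, so one of these values is a unit. By (K) and the
injectivity of restriction to $\mathbf P$, we have
$W_C\in\Zl[\mathbf P]z_U$. Applying $\epsilon_U$, we see that $W_C$ is a
$\Zl$-linear combination of vectors $[g]z_U$. Since $Z(W_C)$ is a unit, so
is one of the $Z([g]z_U)$.
\end{proof}

\section{Tate cohomology of Hecke modules}
In this section, we prove the identity (\ref{intro_identity}).

\subsection{Automorphic forms}\label{forms}
Let $\bG$ be a finite product of unitary groups of totally definite
hermitian spaces over $K$. Let $S$ be a finite set of finite places of $F$
prime to $l$, which contains the places ramified in $K$. In each hermitian
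space we fix a lattice which is self-dual outside $S$. Let $\fn$ be an
ideal of $F$ whose support is $S$ and which is divisible by a rational
integer $\geq3$. Let $U_M\subset\bG(\mathbb A_{M,f})$ be the principal
congruence subgroup of level $\fn$ for the base change of the lattices to
$M$. Then $U_E^\Gamma=U_F$. The group $\bG(M)\times U_M$ acts freely on
$\bG(\mathbb A_{M,f})$, because the stabilizers are finite and
torsion-free. We denote the finite quotient set by $Y_M$.

For each embedding $\iota:F\rightarrow\cK$, let $\cV_\iota$ be an algebraic
representation of $\bG\otimes_\iota\cO$ on a finite free module, which is
irreducible over $\cK$. Let $\cV_M$ be the tensor product of the
$\cV_{\iota|_F}$ over all embeddings $\iota:M\rightarrow\cK$. Put
$$
\cS_M=\cS_M(\fn)=\big\{\phi:\bG(M)\backslash\bG(\mathbb A_{M,f})
\rightarrow\cV_M\ :\ \phi(xu)=u_l^{-1}\phi(x)\text{ for all }u\in U_M\big\}.
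$$
Let $\cS_M^\vee$ be the same module for the dual coefficients. The pairing
$\langle\phi,\phi^\vee\rangle=\sum_{y\in Y_M}\langle\phi(y),\phi^\vee(y)\rangle$
is perfect. For $g\in\bG(\mathbb A_{M,f})$ with trivial components above
$l$, we write $[g]_M$ for the Hecke operator defined by $U_MgU_M$.

For the rest of this section, $E/F$ is unramified outside $S$.

\begin{lemma}\label{fixed}
The natural map $Y_F\rightarrow Y_E^\Gamma$ is bijective.
\end{lemma}
\begin{proof}
Suppose that $x'=axu$, with $x,x'\in\bG(\mathbb A_{F,f})$, $a\in\bG(E)$ and
$u\in U_E$. By freeness, $a$ and $u$ are fixed by $\Gamma$. This proves
injectivity.

The set $H^1(\Gamma,U_E)$ is trivial. At a place of $S$, the local factor
of $U_E$ has pro-order prime to $l$. At the other places, the extension is
unramified and we apply Shapiro's lemma and Lang's theorem. Now let $x$
represent a fixed point, and write $\gamma(x)=a_\gamma^{-1}xu_\gamma$. By
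freeness, $a_\gamma$ and $u_\gamma$ are cocycles. After multiplying $x$ on
the right by an element of $U_E$, we may assume that $u_\gamma=1$. Then the
class of $a_\gamma$ is trivial at all finite places. It is trivial at the
real places, since they split in $E$. By the Hasse principle for hermitian
forms, it is trivial in $H^1(\Gamma,\bG(E))$. Hence
$x\in\bG(E)\bG(\mathbb A_{F,f})$.
\end{proof}

\subsection{The restriction map}
Choose an extension to $E$ of each embedding of $F$. This identifies
$\cV_E$ with $\cV_F^{\otimes\Gamma}$, where $\Gamma$ permutes the factors
and $U_F$ acts diagonally. A basis of $\cV_F$ gives a basis of $\cV_E$
which is permuted by $\Gamma$. It follows that $u\mapsto u^{\otimes\Gamma}$
induces a $U_F$-equivariant additive bijection
$\cV_F/\varpi\rightarrow\widehat T(\cV_E)$, which is semilinear for the map
$c\mapsto c^d$ on $k$. Let $\theta:\cV_E^\Gamma\rightarrow\cV_F/\varpi$ be
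the map defined by its inverse.

The group $\Gamma$ acts on $\cS_E$ by
$(\gamma\Phi)(x)=\gamma(\Phi(\gamma^{-1}x))$. We define
$$
\res:\cS_E^\Gamma\longrightarrow\cS_F/\varpi,\qquad
(\res\Phi)(x)=\theta(\Phi(x))\quad\text{for }x\in\bG(\mathbb A_{F,f}),
$$
and similarly for $\cS_E^\vee$. This map factors through
$\widehat T(\cS_E)$, and $\res(c^d\Phi)=c\res(\Phi)$ for $c\in\cO$. It is
surjective. Indeed, the reduction of $\phi\in\cS_F$ is the restriction of
the form supported on $Y_F$ with values $\phi(x)^{\otimes\Gamma}$. The
second part of the next lemma is an instance of the Brauer homomorphism of
\cite{TV}.

\begin{lemma}\label{smith}
Let $\Phi\in\cS_E^\Gamma$ and $\Phi^\vee\in(\cS_E^\vee)^\Gamma$.
\begin{enumerate}
\item We have $\langle\Phi,\Phi^\vee\rangle\equiv
\langle\res\Phi,\res\Phi^\vee\rangle^d\bmod\varpi$.
\item Let $v\nmid l$ be a finite place which lies in $S$ or splits
completely in $E$. For $g\in\bG(F_v)$, we have
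$\res([g]_E\Phi)=[g]_F\res(\Phi)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The summands in the pairing over $E$ are constant on $\Gamma$-orbits. By
Lemma \ref{fixed}, only the points of $Y_F$ contribute modulo $\varpi$. On
invariant vectors, the pairing of $\cV_E$ with its dual kills traces modulo
$\varpi$. Since
$\langle u^{\otimes\Gamma},u'^{\otimes\Gamma}\rangle=\langle u,u'\rangle^d$,
we obtain (1).

The set of fixed points of $\Gamma$ in $U_EgU_E/U_E$ is $U_FgU_F/U_F$. This
is clear if $v$ splits completely. If $v\in S$, it holds because the
component at $v$ of $U_E\cap gU_Eg^{-1}$ has pro-order prime to $l$, and so
has trivial $H^1$. For $x\in\bG(\mathbb A_{F,f})$, each of the other orbits
contributes a trace to $([g]_E\Phi)(x)$. This proves (2).
\end{proof}

\subsection{The action of the deformation ring}
Let $G$ be one of the factors of $\bG$, attached to a hermitian space of
dimension $m$. Let $\pi$ be an automorphic representation of $G$, of the
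weight and level fixed above, whose transfer to $\GL_m(\mathbb A_K)$ is
cuspidal. We assume that its Galois representation $\rho$ satisfies the
hypotheses of \S\ref{defrings}.

Let $\mathbb T_M\subset{\rm End}(\cS_M)$ be generated by the spherical Hecke
operators of $G$ at the places of $M$ which are prime to $l\fn$ and split
in $KM$. It is reduced, and finite flat over $\cO$. A place $w$ of $KM$
above such a place identifies the local group with $\GL_m$. Let $T_w$ be
the operator defined by ${\rm diag}(\varpi_w,1,\dots,1)$.

We use the following standard consequence of the existence of Galois
representations (\cite[Propositions 3.4.2 and 3.4.4]{CHT},
\cite[Section 3.6]{LTXZZ}). Every maximal ideal $\fm$ of $\mathbb T_M$ has
a semisimple $m$-dimensional representation $\overline\rho_\fm$ of
$\Gal_{KM}$ whose Frobenius traces are the $T_w$. If
$\overline\rho_\fm=\overline\rho|_{\Gal_{KM}}$, there is a surjection from
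$R_M$ onto the localization at $\fm$ which sends the trace of
${\rm Frob}_w$ to $T_w$. We denote this localization by
$\mathbb T_{M,\overline\rho}$, and we set $\mathbb T_{M,\overline\rho}=0$
if there is no such $\fm$. We let $R_M$ act on $\cS_M$ through
$\mathbb T_{M,\overline\rho}$, and by zero on the other localizations. The
action of $R_E$ is compatible with $\Gamma$, as one sees on Frobenius
traces.

\begin{lemma}\label{norms}
For all $t\in R_E$ and $\Phi\in\cS_E^\Gamma$, we have
$\res(\Nm(t)\Phi)=\mu(t)\res(\Phi)$.
\end{lemma}
\begin{proof}
Let $\mathcal H$ be the polynomial ring over $\cO$ on the symbols $T_w$,
where $w$ runs over the places of $KE$ above those places $v\nmid l\fn$ of
$F$ which split completely in $KE$. It acts on $\cS_E$. It also acts on
$\cS_F$, through the map $\mu$ which sends $T_w$ to $T_{w|_K}$. We have
$\Nm(T_w)=[g]_E$ and $\mu(T_w)=[g]_F$ for the same element $g\in G(F_v)$.
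Lemma \ref{smith}(2) therefore gives
\begin{equation}\label{norm_identity}
\res(\Nm(h)\Phi)=\mu(h)\res(\Phi)
\end{equation}
for $h=T_w$. The identity also holds for $h\in\cO$. Since $\Nm$ is a ring
homomorphism to $\widehat T(\mathcal H)$, it holds for all
$h\in\mathcal H$.

The places $w$ used here have density one. By the Chebotarev theorem, the
map $\mathcal H\rightarrow R_E$ defined by Frobenius traces has dense
image. Let $\mathfrak a$ be the inverse image of the maximal ideal of
$R_E$. Suppose that a maximal ideal $\fm$ of $\mathbb T_M$ has inverse image
$\mathfrak a$ in $\mathcal H$. Then $\overline\rho_\fm$ and $\overline\rho$
have the same traces on $\Gal_{KE}$. Since $l>m$, their restrictions to
$\Gal_{KE}$ are isomorphic. By \S\ref{defrings}, we get
$\overline\rho_\fm=\overline\rho|_{\Gal_{KM}}$.

So all other maximal ideals of $\mathbb T_E$ and $\mathbb T_F$ have inverse
image different from $\mathfrak a$. Given $t\in R_E$, the Chinese remainder
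theorem provides $h\in\mathcal H$ which acts as $t$ on $\cS_E/\varpi$ and
as $\mu(t)$ on $\cS_F/\varpi$. The restriction of an invariant form depends
only on its class modulo $\varpi$, so the lemma follows from
(\ref{norm_identity}).
\end{proof}

Let $e_M$ be the Hecke equivariant projector of $\cS_M\otimes_\cO\cK$ onto
the eigenspace for the Frobenius traces of $\rho|_{\Gal_{KM}}$. This is the
part of the $\overline\rho$-localization which is killed by $\fp_M$.

\begin{theorem}\label{projector}
The operators $\eta_Fe_F$ and $\eta_Ee_E$ preserve $\cS_F$ and $\cS_E$.
Assume that $\eta_Fe_F$ is non-zero on $\cS_F/\varpi$. Then
$R_E\rightarrow\mathbb T_{E,\overline\rho}$ is an isomorphism of complete
intersections, and the generator $\eta_E$ can be chosen so that
$$
\res(\eta_Ee_E\Phi)=\eta_Fe_F\res(\Phi)\qquad
\text{for all }\Phi\in\cS_E^\Gamma.
$$
In particular, every element of $\eta_Fe_F(\cS_F/\varpi)$ is the
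restriction of a $\Gamma$-invariant integral eigenform with the eigenvalues
of the base change lift of $\pi$.
\end{theorem}
\begin{proof}
Let $\Delta_F$, $\Delta_E$ and $t$ be as in Proposition \ref{delta}. The
algebra $\mathbb T_M\otimes_\cO\cK$ is a product of fields, and
$\fp_M\Delta_M=0$. Hence $\Delta_M$ acts as $(\Delta_M\bmod\fp_M)e_M$. In
particular, $\Delta_F$ acts as $\eta_Fe_F$, which is therefore integral.
The same argument for the trivial extension $E/E$ shows that $\eta_Ee_E$ is
integral.

By Proposition \ref{delta}(2) and Lemma \ref{norms}, we have
$$
\res(\Delta_E\Phi)=\res(\Nm(t)\Phi)=\Delta_F\res(\Phi)=\eta_Fe_F\res(\Phi).
$$
Since $\res$ is surjective, the hypothesis shows that $\Delta_E\Phi$ is not
divisible by $\varpi$ for some $\Phi$. So the image of $\Delta_E$ is not in
$\varpi\mathbb T_{E,\overline\rho}$. Proposition \ref{delta}(3) now gives
the isomorphism, and allows us to take $\eta_E=\Delta_E\bmod\fp_E$.
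\end{proof}

\section{Periods of base change lifts}
In this section, we deduce Theorem \ref{main} from Theorem \ref{projector}
and Proposition \ref{local}. We return to the notation of the
introduction.

\subsection{}\label{setup}
Put $\bG=G\times G'$, and let $H$ be the diagonal copy of $G$. Fix a lattice
in $V$, and take its direct sum with the ring of integers of $K$ as the
lattice in $V'$. Choose an ideal $\fn_0$, divisible by $4$, such that the
$H$-period is non-zero on the vectors of level $\fn_0$ in
$\pi\otimes\pi'$. Let $\Sigma$ be the support of $\fn_0$. We take $\fn_0$
so divisible that the lattices are self-dual outside $\Sigma$, and that
$\Sigma$ contains the places above the rational primes ramified in $K$.

Let the $\cV_\iota$ be the coefficients attached to the weight of
$\pi\otimes\pi'$. Since the period is non-zero, the $H$-invariants in
$\cV_\iota$ and in its dual have rank one. Choose non-zero invariant
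vectors in each, and let $u_M^\vee\in\cV_M$ and $u_M\in\cV_M^\vee$ be their
tensor products. We make these choices over a number field. A single choice
then serves for all but finitely many $l$.

Let $\fn$ be a multiple of $\fn_0$ prime to $l$, and let $Y_{H,M}$ be the
double coset space of $H$ at level $\fn$. The map $Y_{H,M}\rightarrow Y_M$
is injective, as one sees by projecting to the first factor. Let
$P_{M,\fn}\in\cS_M^\vee(\fn)$ be the function supported on $Y_{H,M}$ whose
value on $H(\mathbb A_{M,f})$ is $u_M$. Define
$P^\vee_{M,\fn}\in\cS_M(\fn)$ in the same way using $u_M^\vee$. Thus
$\langle\phi,P_{M,\fn}\rangle$ is the period of $\phi$ for the counting
measure.

Let $\mathbf e_M$ be the projector onto the forms with transfer
$\Pi_M\otimes\Pi'_M$. It is the product $e_Me'_M$ of the projectors for the
two factors. We define
$$
J_M=\langle\mathbf e_MP^\vee_{M,\fn_0},P_{M,\fn_0}\rangle.
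$$
This is an algebraic number. Over $\mathbb C$, the operator $\mathbf e_F$
is an orthogonal projector, and $P^\vee_{F,\fn_0}$ is a non-zero multiple of
the complex conjugate of $P_{F,\fn_0}$. Hence $J_F\neq0$.

Assume (G1), and let $E/F$ be as in Theorem \ref{main}. The lifts $\Pi_E$
and $\Pi'_E$ exist by \cite{AC}. They are cuspidal, since their Galois
representations are irreducible by \S\ref{defrings}, and they are tempered
by \cite{Car}. We put
$\Sel_S(M)=\Sel_S(M,{\rm ad}\,r)\oplus\Sel_S(M,{\rm ad}\,r')$ and
$\boldsymbol\eta_{M,S}=\eta_{M,S}\eta'_{M,S}$.

\subsection{Change of level}
Let $Q$ be a finite set of admissible places, and put $S=\Sigma\cup Q$. The
inverse of an Euler factor $L_v(\frac12,\Pi\times\Pi')$, for $v\in Q$, is a
product of terms $1-x$ with $x$ an $l$-adic unit. Admissibility says that
no such $x$ reduces to $1$. Over $E$, the numbers $x$ are replaced by
$l$-power powers, which have the same property. So Proposition \ref{local}
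applies at every place of $M$ above $Q$. Put
$$
J_M^S=J_M\,\frac{L_Q(1,\Ad_M)}{L_Q(\frac12,\Pi_M\times\Pi'_M)},
$$
where $L_Q$ is the product of the Euler factors above $Q$. For an ideal
$\fq$ of $F$ with support $Q$, and for $g\in\bG(M_Q)$, put $\fn=\fn_0\fq$
and
$$
j_M(\fq,g)=\langle\mathbf e_M[g]_MP^\vee_{M,\fn},P_{M,\fn}\rangle.
$$

\begin{lemma}\label{level}
The minimum of $\ord j_M(\fq,g)$, over all $\fq$ and $g$, is $\ord J_M^S$.
\end{lemma}
\begin{proof}
We extend scalars to $\overline{\mathbb Q}_l$. Let $\sigma$ be the
unramified representation of $\bG(M_Q)$ determined by
$\Pi_M\otimes\Pi'_M$. We use the notation of \S\ref{local_setup} for the
products over the places of $Q$. Let $\mathcal A$ be the union of the
spaces $\mathbf e_M\cS_M(\fn_0\fq)$, and put
$\mathcal A_0=\mathbf e_M\cS_M(\fn_0)$. By the compatibility of transfer
with the local correspondence at split places, we have
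$\mathcal A=\mathcal A_0\otimes\sigma$, with $\mathcal A_0$ embedded as
$\mathcal A_0\otimes W_0$. The transpose of $\mathbf e_M$ similarly cuts out
$\mathcal A^\vee=\mathcal A_0^\vee\otimes\sigma^\vee$.

Let $U$ be the component at $Q$ of the level $\fn$. The pairing
$\vol(U)\langle\ ,\ \rangle_\fn$ is independent of the level and is
$\bG(M_Q)$-invariant. The linear form
$\vol(U\cap H(M_Q))\langle\ ,P_{M,\fn}\rangle$ is independent of the level
and is $H(M_Q)$-invariant. So they factor through $B$ and $Z$ respectively.
We evaluate them on spherical vectors using (\ref{unramified}). Up to
$l$-adic units, we find that on $U$-fixed vectors
$$
\langle\ ,\ \rangle_\fn=L(1,\sigma,\Ad)^{-1}\langle\ ,\ \rangle_{\fn_0}\otimes B,
\qquad
\langle\ ,P_{M,\fn}\rangle=L(\tfrac12,\sigma)^{-1}\langle\ ,P_{M,\fn_0}\rangle\otimes Z.
$$
The analogous formula holds for $P^\vee_{M,\fn}$. Hence, up to a unit,
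$$
\mathbf e_MP^\vee_{M,\fn}=\frac{L(1,\sigma,\Ad)}{L(\frac12,\sigma^\vee)}\,
(\mathbf e_MP^\vee_{M,\fn_0})\otimes z_U.
$$
It follows that $j_M(\fq,g)\sim J_M^S\,Z([g]z_U)$. The last factor is a
product over the places above $Q$, and we conclude by Proposition
\ref{local}.
\end{proof}

\begin{lemma}\label{selmer}
We have $\ord\boldsymbol\eta_{F,S}\leq
\ord\boldsymbol\eta_{F,\Sigma}-\ord L_Q(1,\Ad_F)$.
\end{lemma}
\begin{proof}
Put $D=({\rm ad}\,r\oplus{\rm ad}\,r')\otimes\cK/\cO$. This module is
unramified at $Q$. Restriction to the inertia groups embeds
$\Sel_S(F)/\Sel_\Sigma(F)$ in $\bigoplus_{v\in Q}H^0(F_v,D(-1))$. The length
of $H^0(F_v,D(-1))$ is the valuation of the determinant of $1-{\rm Frob}_v$
on $({\rm ad}\,r\oplus{\rm ad}\,r')(-1)$. Since the adjoint representations
are self-dual, this valuation is $-\ord L_v(1,\Ad_F)$.
\end{proof}

\subsection{The congruence}

\begin{proposition}\label{unit}
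Under the hypotheses of Theorem \ref{main}, the number
$\boldsymbol\eta_{E,S}J_E^S$ is an $l$-adic unit.
\end{proposition}
\begin{proof}
By the first assertion of Theorem \ref{projector}, all the numbers
$\boldsymbol\eta_{M,S}\,j_M(\fq,g)$ are integral. Lemma \ref{selmer}, the
admissibility of $Q$ and (G2) give
$$
\ord(\boldsymbol\eta_{F,S}J_F^S)\leq\ord(\boldsymbol\eta_{F,\Sigma}J_F)=0.
$$
By Lemma \ref{level}, there are $\fq$ and $g\in\bG(F_Q)$ such that
$\boldsymbol\eta_{F,S}\,j_F(\fq,g)$ is a unit. In particular, the operators
$\eta_Fe_F$ and $\eta'_Fe'_F$ are both non-zero modulo $\varpi$ at the level
$\fn=\fn_0\fq$. So Theorem \ref{projector} applies to both factors of $\bG$.

The function $P_{E,\fn}$ is $\Gamma$-invariant. By Lemma \ref{fixed}
applied to $H$, the intersection of $Y_{H,E}$ with $Y_F$ is $Y_{H,F}$. Since
$u_E=u_F^{\otimes\Gamma}$, we get $\res P_{E,\fn}=P_{F,\fn}$. The same holds
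for $P^\vee_{E,\fn}$. Theorem \ref{projector} and Lemma \ref{smith}(2) now
give
$$
\res\big(\boldsymbol\eta_{E,S}\mathbf e_E[g]_EP^\vee_{E,\fn}\big)
=\boldsymbol\eta_{F,S}\mathbf e_F[g]_FP^\vee_{F,\fn}\bmod\varpi.
$$
We pair with $P_{E,\fn}$ and use Lemma \ref{smith}(1) to obtain
\begin{equation}\label{congruence}
\boldsymbol\eta_{E,S}\,j_E(\fq,g)\equiv
\big(\boldsymbol\eta_{F,S}\,j_F(\fq,g)\big)^d\pmod\varpi.
\end{equation}
So the minimum of the valuations of the numbers $\boldsymbol\eta_{E,S}\,j_E$
is zero. The proposition follows from Lemma \ref{level} for $M=E$.
\end{proof}

\begin{remark}\rm
The proof also shows that, for each of $\pi$ and $\pi'$, the ring $R_{E,S}$
is a complete intersection and is isomorphic to the Hecke algebra at level
$\fn$. This is an integral statement, with no restriction on the
ramification at $Q$.
\end{remark}

\subsection{The Ichino--Ikeda formula}
Let $D_M$ be the absolute value of the discriminant of $M$.

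\begin{lemma}\label{II}
There is a constant $\Omega\in\mathbb C^\times$ such that
$$
J_M=\frac14D_M^{-(n+1)^2/2}\,\Omega^{[M:F]}\,
\frac{L^\Sigma(\frac12,\Pi_M\times\Pi'_M)}{L^\Sigma(1,\Ad_M)}
$$
for $M=F$, and for $M=E$ whenever $\Sigma$ splits completely in $E$.
\end{lemma}
\begin{proof}
Let $\kappa$ and $\kappa'$ be the Tamagawa volumes, in $G(\mathbb A_M)$ and
$G'(\mathbb A_M)$, of the product of the archimedean group with the subgroup
of level $\fn_0$. Let $\chi$ be the quadratic character of $KM/M$, and put
$\zeta=\prod_{i=1}^{n+1}L^\Sigma(i,\chi^i)$. We recall the formula
conjectured in \cite{Har} and proved in \cite[Theorem 1.10]{BPLZZ}. Let
$\sigma$ be an automorphic representation of $\bG(\mathbb A_M)$ with transfer
$\Pi_M\otimes\Pi'_M$. Let $\phi\in\sigma$ and $\phi^\vee\in\sigma^\vee$ be
factorizable vectors which are spherical outside $\Sigma$. With Tamagawa
measures on the left,
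$$
\frac{\int_{[H]}\phi\int_{[H]}\phi^\vee}{\int_{[\bG]}\phi\phi^\vee}
=\frac{\kappa\zeta}{4}\,
\frac{L^\Sigma(\frac12,\Pi_M\times\Pi'_M)}{L^\Sigma(1,\Ad_M)}
\prod_{w\in\Sigma\cup\infty}\int_{H(M_w)}
\frac{\langle h\phi_w,\phi_w^\vee\rangle}{\langle\phi_w,\phi_w^\vee\rangle}\,dh.
$$
Here $dh$ gives volume one to the local level subgroup, or to $H(M_w)$ if
$w$ is archimedean.

The number $J_M$ is the sum of
$\langle\phi,P_{M,\fn_0}\rangle\langle P^\vee_{M,\fn_0},\phi^\vee\rangle$
over dual bases of the image of $\mathbf e_M$ and of its dual. Since $\Pi_M$
and $\Pi'_M$ are cuspidal, every member of the global packet occurs with
multiplicity one (\cite[Theorem 1.7.1]{KMSW}). The sum therefore factors
into local sums. Passing from counting measures to Tamagawa measures
introduces the factor $\kappa\kappa'/\kappa^2$. We obtain
$$
J_M=\frac{\kappa'\zeta}{4}\,
\frac{L^\Sigma(\frac12,\Pi_M\times\Pi'_M)}{L^\Sigma(1,\Ad_M)}
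\prod_{w\in\Sigma\cup\infty}c_w.
$$
The constant $c_w$ depends only on the local packet and on the local level,
or on the chosen invariant vectors if $w$ is archimedean. As these places
split completely, $c_w$ depends only on the place of $F$ below $w$.

Finally, compute $\kappa'$ with an invariant top form on $G'$ defined over
$F$. At a finite place $w\notin\Sigma$, a generator of the integral top
forms gives the hyperspecial subgroup the volume
$\prod_iL_w(i,\chi^i)^{-1}$. Hence
$\kappa'\zeta=D_M^{-(n+1)^2/2}c^{[M:F]}$, with $c$ independent of $M$. We
take $\Omega=c\prod_vc_v$, where $v$ runs over the places of $F$ in
$\Sigma\cup\infty$. It is non-zero, since $J_F\neq0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
\subsubsection{}
By Proposition \ref{unit}, we have $J_E\neq0$. So the $H$-period is non-zero
on an automorphic representation of $\bG(\mathbb A_E)$ with transfer
$\Pi_E\otimes\Pi'_E$. This implies $L(\frac12,\Pi_E\times\Pi'_E)\neq0$, by
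\cite[Theorem 1.8]{BPLZZ}. We have
$$
L(s,\Pi_E\times\Pi'_E)=\prod_\tau L(s,\Pi\times\Pi'\otimes\tau)^{\dim\tau},
$$
where $\tau$ runs over the irreducible representations of $\Gamma$. Each
$\tau$ is induced from a character $\xi$ of a subgroup $\Gal(E/E_0)$, and
$E_0/F$ is a tower of cyclic extensions. Its factor is therefore
$L(s,\Pi_{E_0}\times\Pi'_{E_0}\otimes\xi)$. This function is entire, since
the two cuspidal representations have different ranks. Hence no factor
vanishes at $s=\frac12$, which proves (1).

\subsubsection{}
Assume that $\Sigma$ splits completely in $E$. The prime $l$ is odd and
unramified in $E$, so Lemma \ref{II} gives
$$
J_E^S\sim\Omega^{d}\,\frac{L^S(\frac12,\Pi_E\times\Pi'_E)}{L^S(1,\Ad_E)}.
$$
Since $\ord\boldsymbol\eta_{E,S}$ is the length of $\Sel_S(E)$, assertion (2)
follows from Proposition \ref{unit}.

\subsubsection{}
We prove the last assertion. The main theorem of \cite[Section 3.6]{LTXZZ}
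identifies $R_{F,\Sigma}$ with the localized Hecke algebra at level $\fn_0$.
Besides the conditions of \S\ref{defrings}, it assumes that $l\geq2(m+1)$,
that $\overline\rho$ is absolutely irreducible on $\Gal_{K(\zeta_l)}$, and
that every local lifting of $\overline r$ at a place of $\Sigma$ is
minimally ramified. By \cite[Section 4]{LTXZZ}, these conditions hold for
all but finitely many $l$ when there is a supercuspidal component. The same
holds for symmetric powers of an elliptic curve without complex
multiplication, where the irreducibility follows from \cite{Ser}.

There are finitely many systems of eigenvalues of the given weight and
level. For large $l$, no two of them are congruent, so the localized Hecke
algebra is $\cO$. Then $\Sel_\Sigma(F)=0$. For large $l$, the non-zero
algebraic number $J_F$ is a unit. Thus (G1) and (G2) hold. \qed

\subsection{Proof of Corollary \ref{elliptic}}
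By \cite{NT} and \cite{AC}, the two symmetric powers correspond to cuspidal
representations $\Pi$ and $\Pi'$ over $K$. They are conjugate self-dual and
cohomological for the trivial coefficients. By \cite[Theorem 1.8]{BPLZZ},
the hypothesis provides $V$, $\pi$ and $\pi'$ with non-zero period. For these
weights, $V$ can be taken positive definite (\cite[Lemma 8.2.1]{BBK}). So
Theorem \ref{main} applies for all large $l$. Let $\mathcal Q$ be the set of
admissible primes which are congruent to $1$ modulo $l$. It remains to show
that $\mathcal Q$ has positive density.

For large $l$, the group $\Gal_{K(\zeta_l)}$ acts on each of $A[l]$ and
$A'[l]$ through the full group ${\rm SL}_2(\mathbb F_l)$ (\cite{Ser}). The
automorphisms of ${\rm PSL}_2(\mathbb F_l)$ are induced by
$\GL_2(\mathbb F_l)$. By Goursat's lemma, the joint image therefore contains
a conjugate of the diagonal subgroup. In particular, it contains $(-1,-1)$.
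This element acts as $-1$ on ${\rm Sym}^{n-1}\otimes{\rm Sym}^n$. At a prime
outside $\Sigma$ with this Frobenius class, the inverse of the Euler factor
is congruent to a power of $2$, so the prime lies in $\mathcal Q$. We
conclude by the Chebotarev theorem. \qed

\begin{thebibliography}{CFKSV}

\bibitem[AGRS]{AGRS}
A.~Aizenbud, D.~Gourevitch, S.~Rallis and G.~Schiffmann, \emph{Multiplicity
one theorems}, Ann. of Math. (2) \textbf{172} (2010), 1407--1434.

\bibitem[AC]{AC}
J.~Arthur and L.~Clozel, \emph{Simple algebras, base change, and the advanced
theory of the trace formula}, Annals of Mathematics Studies, vol.~120,
Princeton University Press, 1989.

\bibitem[Ber]{Ber}
J.~Bernstein, \emph{$P$-invariant distributions on ${\rm GL}(N)$ and the
classification of unitary representations of ${\rm GL}(N)$ (non-Archimedean
case)}, Lecture Notes in Math., vol.~1041, Springer, 1984, pp.~50--102.

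\bibitem[BLZZ]{BPLZZ}
R.~Beuzart-Plessis, Y.~Liu, W.~Zhang and X.~Zhu, \emph{Isolation of cuspidal
spectrum, with application to the Gan--Gross--Prasad conjecture}, Ann. of
Math. (2) \textbf{194} (2021), 519--584.

\bibitem[BH]{BH}
W.~Bruns and J.~Herzog, \emph{Cohen--Macaulay rings}, revised edition,
Cambridge University Press, 1998.

\bibitem[Car]{Car}
A.~Caraiani, \emph{Local-global compatibility and the action of monodromy on
nearby cycles}, Duke Math. J. \textbf{161} (2012), 2311--2413.

\bibitem[CH]{CH}
G.~Chenevier and M.~Harris, \emph{Construction of automorphic Galois
representations, II}, Camb. J. Math. \textbf{1} (2013), 53--73.

\bibitem[CHT]{CHT}
L.~Clozel, M.~Harris and R.~Taylor, \emph{Automorphy for some $l$-adic lifts
of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES
\textbf{108} (2008), 1--181.

\bibitem[CFKSV]{CFKSV}
J.~Coates, T.~Fukaya, K.~Kato, R.~Sujatha and O.~Venjakob, \emph{The
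${\rm GL}_2$ main conjecture for elliptic curves without complex
multiplication}, Publ. Math. IH\'ES \textbf{101} (2005), 163--208.

\bibitem[dSRS]{dSRS}
B.~de Smit, K.~Rubin and R.~Schoof, \emph{Criteria for complete
intersections}, Modular forms and Fermat's last theorem, Springer, 1997,
pp.~343--356.

\bibitem[DN]{DN}
S.~Dhar and S.~Nadimpalli, \emph{Families over the integral Bernstein Center
and Tate cohomology of local Base change lifts for ${\rm GL}_n(F)$},
arXiv:2401.13295.

\bibitem[DD]{DD}
T.~Dokchitser and V.~Dokchitser, \emph{Computations in non-commutative Iwasawa
theory}, Proc. Lond. Math. Soc. (3) \textbf{94} (2007), 211--272.

\bibitem[EH]{EH}
M.~Emerton and D.~Helm, \emph{The local Langlands correspondence for
${\rm GL}_n$ in families}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{47}
(2014), 655--722.

\bibitem[FKK]{FKK}
J.~Fearnley, H.~Kisilevsky and M.~Kuwata, \emph{Vanishing and non-vanishing
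Dirichlet twists of $L$-functions of elliptic curves}, J. Lond. Math. Soc. (2)
\textbf{86} (2012), 539--557.

\bibitem[Fen]{Feng}
T.~Feng, \emph{Modular functoriality in the local Langlands correspondence},
arXiv:2312.12542.

\bibitem[Har]{Har}
R.~N. Harris, \emph{The refined Gross--Prasad conjecture for unitary groups},
Int. Math. Res. Not. IMRN (2014), 303--389.

\bibitem[Hid]{Hida}
H.~Hida, \emph{Modular forms and Galois cohomology}, Cambridge University
Press, 2000.

\bibitem[JPSS]{JPSS}
H.~Jacquet, I.~Piatetski-Shapiro and J.~Shalika, \emph{Rankin--Selberg
convolutions}, Amer. J. Math. \textbf{105} (1983), 367--464.

\bibitem[JS]{JS}
H.~Jacquet and J.~Shalika, \emph{On Euler products and the classification of
automorphic representations I, II}, Amer. J. Math. \textbf{103} (1981),
499--558 and 777--815.

\bibitem[Jan]{Jan}
F.~Januszewski, \emph{Non-abelian $p$-adic Rankin--Selberg $L$-functions and
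non-vanishing of central $L$-values}, arXiv:1708.02616.

\bibitem[KMSW]{KMSW}
T.~Kaletha, A.~M\'inguez, S.~W. Shin and P.-J. White, \emph{Endoscopic
classification of representations: inner forms of unitary groups},
arXiv:1409.3731.

\bibitem[KN]{KN}
D.~Kriz and A.~C. Nordentoft, \emph{Horizontal $p$-adic $L$-functions},
arXiv:2310.20678.

\bibitem[LTXZZa]{LTXZZ}
Y.~Liu, Y.~Tian, L.~Xiao, W.~Zhang and X.~Zhu, \emph{Deformation of rigid
conjugate self-dual Galois representations}, arXiv:2108.06998.

\bibitem[LTXZZb]{BBK}
Y.~Liu, Y.~Tian, L.~Xiao, W.~Zhang and X.~Zhu, \emph{On the
Beilinson--Bloch--Kato conjecture for Rankin--Selberg motives}, Invent. Math.
\textbf{228} (2022), 107--375.

\bibitem[NT]{NT}
J.~Newton and J.~Thorne, \emph{Symmetric power functoriality for holomorphic
modular forms, II}, Publ. Math. IH\'ES \textbf{134} (2021), 117--152.

\bibitem[Ric]{Ric}
T.~Ricoul, \emph{A divisibility of automorphic periods for the real quadratic
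base change of ${\rm GL}_3$}, arXiv:2609.26477.

\bibitem[Ron]{Ron}
N.~Ronchetti, \emph{Local base change via Tate cohomology}, Represent. Theory
\textbf{20} (2016), 263--294.

\bibitem[Ser]{Ser}
J.-P. Serre, \emph{Propri\'et\'es galoisiennes des points d'ordre fini des
courbes elliptiques}, Invent. Math. \textbf{15} (1972), 259--331.

\bibitem[TU]{TU}
J.~Tilouine and E.~Urban, \emph{Integral period relations and congruences},
Algebra Number Theory \textbf{16} (2022), 647--695.

\bibitem[TV]{TV}
D.~Treumann and A.~Venkatesh, \emph{Functoriality, Smith theory, and the Brauer
homomorphism}, Ann. of Math. (2) \textbf{183} (2016), 177--228.

\bibitem[Zha]{Zha}
W.~Zhang, \emph{Automorphic period and the central value of Rankin--Selberg
$L$-function}, J. Amer. Math. Soc. \textbf{27} (2014), 541--612.

\end{thebibliography}

\end{document}
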